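\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\defn}[1]{\textcolor{blue}{\emph{#1}}}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Universality and Higher Order Rigidity of Polyhedra}
\author{Claude}
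\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rigidity of triangulated spheres embedded in $\RR^3$. We prove that every compact real algebraic set is isomorphic to a union of components of the realization space of such a polyhedron, with no self-intersections anywhere on those components. We also prove that deciding whether an embedded polyhedron is rigid is complete for the universal theory of the reals. We then turn to rigidity orders. The higher order flexes of a polyhedron are governed by the gradient of a single function, and we show that, up to scale and to any finite order, this function is arbitrary. It follows that the rigidity orders of embedded polyhedra are exactly $1$, $2$ and the rational numbers that are at least $3$. The proofs rest on a general method for removing the self-intersections of a flexible polyhedron.
\end{abstract}

\section{Introduction}

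The oldest question in rigidity theory asks when a closed polyhedral surface can move while its faces stay rigid. Cauchy showed that convex polyhedra cannot. Bricard \cite{bricard} found flexible octahedra, all of which intersect themselves. Gluck \cite{gluck} proved that almost every triangulated sphere is rigid, and Connelly \cite{con77} then found an embedded one that is flexible. The embedded examples found since have been constructed one family at a time, and little is known about which motions are possible.

Between the generic polyhedra and the flexible ones lie those that are rigid but not first order rigid. Much of the theory of higher order rigidity was developed to deal with them \cite{con80,alex,stachel}. For general frameworks this theory has a known pitfall. The cusp mechanism of Connelly and Servatius \cite{conser} has no third order flex in the classical sense, and yet it moves. Gortler, Holmes-Cerfon and Theran \cite{ght} recently avoided the pitfall by defining the rigidity order of a framework through the growth of an energy. They showed that the order is rational and is not fractional below $3$. They did not determine which values occur.

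There are reasons to hope that polyhedra are better behaved than general frameworks. The wild behavior of linkages is produced by gadgets in the style of Kempe \cite{kempe,km}, to which one adds a bar whenever one wants a new equation. A triangulated sphere has no room for another bar. Its motions obey conservation laws, since both its total mean curvature \cite{alexander} and its volume \cite{sabitov} are constant. Moreover, embeddedness is hard to achieve even in a single flexible example. One might therefore look for a classification of embedded flexible polyhedra, or for an efficient rigidity test that is special to them.

This paper shows that embedded polyhedra are as complicated as they could be. The results are the following.

Theorem~\ref{thm:univ} realizes every compact real algebraic set as a space of motions of an embedded triangulated sphere. In particular every closed manifold occurs, every real algebraic singularity occurs, and there are embedded polyhedra that are cusp mechanisms. Theorem~\ref{thm:hard} shows that testing an embedded polyhedron for rigidity is exactly as hard as testing an arbitrary framework.

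Theorems~\ref{thm:pot} and~\ref{thm:orders} describe the higher order theory. The edge length equations of a polyhedron reduce to the critical point equations of one function, and to any finite order there is no further restriction. We deduce the complete list of rigidity orders.

The proof has three parts. In Section~\ref{sec:energy} we show how to freeze any set of dihedral angles without leaving the class of embedded triangulated spheres. This replaces the operation of adding a bar. In Section~\ref{sec:hinge} we build a planar network of Bricard octahedra that evaluates polynomials. The network intersects itself badly. In Section~\ref{sec:embed} we use braids to show that self-intersections can always be removed. This last step applies to any flexible polyhedron with distinct vertices (Theorem~\ref{thm:embed}).

\section{Polyhedra - Background and definitions}

\begin{definition}
A \defn{polyhedron} is a framework $P=(G,\p)$ in $\RR^3$, where $G=(V,E)$ is the graph of an oriented simplicial triangulation of the $2$-sphere, such that no face is degenerate. It is \defn{embedded} if the piecewise linear (PL) map from the sphere to $\RR^3$ determined by $\p$ is injective.
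\end{definition}

Unless we say otherwise, we identify configurations that differ by an orientation preserving isometry. Pinning one face then makes \defn{configuration space} an open subset of $\RR^{3|V|-6}$, and $3|V|-6=|E|$. The edge lengths $\ell=(\ell_e)$ and the oriented dihedral angles $\theta=(\theta_e)$ are analytic on this space. We write $\Delta\ell$ and $\Delta\theta$ for their changes from their values at $\p$. A set of edges as a subscript selects the corresponding coordinates.

\begin{definition}
The \defn{realization space} $\CC(P)$ is the set of configurations with $\Delta\ell=0$. The polyhedron is \defn{rigid} if $\p$ is isolated in $\CC(P)$. A \defn{finite flex} is a non-constant analytic path in $\CC(P)$ starting at $\p$. The space of \defn{first order flexes} is $K:=\ker d\ell_\p$. We call $\p$ \defn{regular} if $\CC(P)$ is a manifold of dimension $\dim K$ near $\p$.
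\end{definition}

Regularity and embeddedness are both open conditions in $\CC(P)$.

Let $g$ be a real analytic map with an isolated zero at the origin. There is a least exponent $L(g)$ such that $|g(x)|\ge c|x|^{L(g)}$ near the origin for some $c>0$, and
\begin{equation}\label{eq:L}
L(g)=\max_{x(t)}\frac{\ord g(x(t))}{\ord x(t)} .
\end{equation}
Here $x(t)$ runs over the non-constant analytic trajectories at the origin, and $\ord$ is the order of vanishing at $t=0$. (Apply \cite{netto} to $|g|^2$.)

\begin{definition}
The \defn{rigidity order} of a rigid polyhedron is $L(\Delta\ell)$, with $\p$ as the origin.
\end{definition}

This is the definition of \cite[Section 4]{ght}, written for the harmonic spring energy $\frac12|\Delta\ell|^2$. In their language, \eqref{eq:L} is the maximum of $(k+1)/j$ over all $(j,k)$-flexes. We will use the following fact.

\begin{theorem}[{\cite[Sections 4 and 5]{ght}}]\label{thm:ght}
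The rigidity order of a rigid framework is $1$, $2$, or a rational number that is at least $3$.
\end{theorem}

\section{Main results}

\begin{mdframed}
\begin{theorem}\label{thm:univ}
Let $Z\subset\RR^n$ be a non-empty compact real algebraic set. Then there are a polyhedron $P$ and an analytic embedding $\Psi$ of a neighborhood of $Z$ in $\RR^n$ into its configuration space, such that $\Psi(Z)$ is a union of connected components of $\CC(P)$ and every polyhedron in $\Psi(Z)$ is embedded. On $\Psi(Z)$, the inverse of $\Psi$ is given by rational functions of the vertex coordinates.
\end{theorem}
\end{mdframed}

\begin{remark}
We make no claim about the other components of $\CC(P)$, which include the mirror images of the polyhedra in $\Psi(Z)$. The motions that we construct have small amplitude.
\end{remark}

Recall that $\forall\RR$ is the class of problems that reduce in polynomial time to deciding a universal sentence over the reals. It contains co-NP.

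\begin{theorem}\label{thm:hard}
It is $\forall\RR$-complete to decide whether an embedded polyhedron with rational coordinates is rigid.
\end{theorem}

\begin{theorem}\label{thm:pot}
\begin{enumerate}[\rm (a)]
\item Let $P$ be a polyhedron with $\dim K=n\ge1$. There are analytic coordinates $(x,y)\in\RR^n\times\RR^{|E|-n}$ centered at $\p$, and an analytic function $F$, such that for a suitable ordering of the edges
\[
\Delta\ell=(\nabla_xF(x,y),\,y).
\]
The \defn{potential} $f(x):=F(x,0)$ is $O(|x|^3)$. The polyhedron is rigid if and only if the origin is an isolated critical point of $f$, and its rigidity order is then $L(\nabla f)$.
\item For all $n\ge1$ and $k\ge3$ there is a graph $G$ with the following property. For every real polynomial $f$ in $n$ variables whose terms have degrees between $3$ and $k$, there is an embedded polyhedron $(G,\p)$ with $\dim K=n$ and with potential $\eps f+O(|x|^{k+1})$ for some $\eps>0$.
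\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:orders}
The set of rigidity orders of embedded polyhedra is $\{1,2\}\cup(\QQ\cap[3,\infty))$.
\end{theorem}

So Theorem~\ref{thm:ght} is sharp, and this is also the set of rigidity orders of all frameworks in $\RR^3$.

\begin{theorem}\label{thm:embed}
Let $P$ be a polyhedron whose vertices are distinct points. Then there is an embedded polyhedron $P'$, whose vertices include those of $P$, such that every finite flex of $P$ extends, for small times, to a finite flex of $P'$.
\end{theorem}

\subsection{Related work}

Universality for planar linkages goes back to Kempe \cite{kempe} and was proved in modern form by Kapovich and Millson \cite{km}. Schaefer \cite{schaefer} showed that rigidity of frameworks is $\forall\RR$-complete. Abel et al.\ \cite{abel} obtained universality and hardness for non-crossing linkages in the plane. For surfaces, Akitaya et al.\ \cite{akitaya} proved that rigid foldability of a flat sheet with free boundary is NP-hard. None of these constructions gives closed surfaces.

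We use two of Bricard's three families of octahedra. The description of the third family by proportional half-angle tangents follows Gaifullin \cite{gaicross}. Tents and crinkles are Connelly's devices \cite{con77} for removing particular self-intersections. They underlie the recent examples in \cite{ggls,heguest,atlason}, some of which have several degrees of freedom. What is new in Section~\ref{sec:embed} is that crinkles always suffice, once the faces may be replaced by bent surfaces. See \cite{gaisurvey} for a survey of flexible polyhedra and their realization spaces.

Theorem~\ref{thm:pot}(a) is a short consequence of the Schl\"afli formula, and the idea behind it is not new. It is a form of the variational principle for the discrete Hilbert--Einstein functional \cite{izm}; see \cite{ak} for a symplectic version. Our contribution is the converse, part (b). Stachel \cite{stachel} studied the higher order flexes of octahedra. In \cite{ght}, an example of Nawratil \cite[Example 7]{naw} is mentioned as a likely framework of fractional order.

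\section{Polyhedra and energy}\label{sec:energy}

The Schl\"afli formula states that $\sum_e\ell_e\,d\theta_e=0$ on configuration space \cite{alexander}. Its exterior derivative is $\sum_e d\ell_e\wedge d\theta_e=0$. Hence, for tangent vectors $u,w$ at any configuration,
\begin{equation}\label{eq:orth}
d\ell(u)=0\quad\Longrightarrow\quad\langle d\ell(w),d\theta(u)\rangle=0 .
\end{equation}
Both results of this section come from this identity.

\subsection{The potential}

\begin{proof}[Proof of Theorem~\ref{thm:pot}(a)]
A first order flex with $d\theta=0$ moves all the faces by the same infinitesimal isometry. So $d\theta$ is injective on $K$, and there is a set $J$ of $n$ edges such that $d\theta_J:K\to\RR^J$ is bijective. For any such $J$, put
\[
x:=\Delta\theta_J,\qquad y:=\Delta\ell_{E\setminus J}.
\]
Suppose that $dx(w)=0$ and $dy(w)=0$ at $\p$. By \eqref{eq:orth}, $d\ell_J(w)$ is orthogonal to $d\theta_J(K)=\RR^J$. Thus $w\in K$, and then $w=0$. So $(x,y)$ are coordinates.

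The form $\sum_{e\in J}\Delta\ell_e\,d\theta_e-\sum_{e\notin J}\Delta\theta_e\,d\ell_e$ is closed. Its primitive $F$ with $F(0,0)=0$ satisfies
\begin{equation}\label{eq:F}
\nabla_xF=\Delta\ell_J,\qquad \partial F/\partial y_e=-\Delta\theta_e\quad(e\notin J).
\end{equation}
The space $K$ has dimension $n$, so it is the whole subspace $dy=0$. Hence the gradient and the Hessian of $f$ vanish at the origin. The last assertion holds because $|\Delta\ell|$ is bounded above and below by positive multiples of $|\nabla f(x)|+|y|$.
\end{proof}

\subsection{Freezing dihedral angles}

We would like to impose the additional equations $\Delta\theta_S=0$, for a set $S$ of edges. These make the system overdetermined, so we cannot impose them directly. Instead we place a vertex of degree four close to each edge of $S$. It acts like a weak torsion spring, adding a small multiple of $(\Delta\theta_e)^2$ to the potential. When all these multiples have the same sign, the only nearby critical points are those at which every spring is at rest.

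\begin{proposition}\label{prop:freeze}
Let $P=(G,\p)$ be a polyhedron, let $S\subset E$, and let $\CC_S\subset\CC(P)$ be defined by $\Delta\theta_S=0$. Let $W\subset\CC_S$ be a compact set of embedded polyhedra containing $\p$. Assume that $W=\{\p\}$ or that all points of $W$ are regular. Then there is a polyhedron $P^S$, obtained by adding vertices according to a polynomial rule $\q\mapsto\q^S$, with the following properties.
\begin{enumerate}[\rm (a)]
\item The rule maps $\CC_S$ into $\CC(P^S)$, and maps $W$ to a set $W^S$ of embedded polyhedra. The edges outside $S$ survive. On $\CC_S$, their dihedral angles are only shifted by constants.
\item A first order flex of $P^S$ is determined by its restriction to the old vertices. The restriction is a first order flex of $P$ with $d\theta_S=0$, and it has the same $d\theta_e$ for $e\in E\setminus S$.
\item If the points of $W$ are regular, then $\CC(P^S)$ coincides with the image of $\CC_S$ near $W^S$.
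\item If $W=\{\p\}$ and $\p$ is rational, then a rational $P^S$ can be computed in polynomial time.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof we use unpinned configurations.

{\bf Tents.} Replace each face by three triangles whose common apex is the centroid of the face plus $\eta\,u\times v$, where $u,v$ are consecutive side vectors. For small $\eta>0$ the polyhedra of $W$ stay embedded. Each apex is held by three independent bars. So the realization space is locally unchanged, as are the first order flexes, and on the realization space the old dihedral angles are shifted by constants. Choose $\eta$ so that the two faces at each edge of $S$ are not coplanar. From now on $\ell$ and $\theta$ refer to this tented polyhedron, in which no face has two edges in $S$.

The rank of $d\ell$ is locally constant on $W$. So there is a constant $C$ such that, at every point of $W$,
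\begin{equation}\label{eq:C}
|d\theta(v)|\le C\,|d\ell(v)|\qquad\text{for all } v\perp\ker d\ell .
\end{equation}

{\bf Springs.} Let $e=ab\in S$ have faces $abc$ and $abd$. Remove $e$, and join $a,b,c,d$ to a new vertex
\[
o=\lambda_aa+\lambda_bb+\lambda_cc+\lambda_dd .
\]
The coefficients sum to $1$, with $\lambda_a,\lambda_b$ close to $\frac12$ and $\lambda_c,\lambda_d$ small and non-zero. Doing this for all $e\in S$ defines $P^S$. It is a small perturbation of a subdivision, so the polyhedra of $W^S$ are embedded. On $\CC_S$ each tetrahedron $abcd$ moves rigidly. This proves (a).

Hold the lengths $ac,cb,bd,da$ fixed. Then $|cd|^2$ is a function of $\ell_e$ and $\theta_e$, say with $d|cd|^2=\mu\,d\theta_e+\mu'\,d\ell_e$. Here $\mu\ne0$, because $a,b,c,d$ are not coplanar. The vertex $o$ is locally determined by the three independent bars $oa,oc,od$, and it remains to impose the length of $ob$. With $\lambda_o:=-1$, we have
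$\sum_{i<j}\lambda_i\lambda_j\,d|ij|^2=-d\,|\sum_i\lambda_i\q_i|^2=0$ at the given position of these five points. So, when the seven lengths just mentioned are fixed,
\[
\lambda_b\,d|ob|^2=(2\lambda_a\lambda_b\ell_e+\lambda_c\lambda_d\mu')\,d\ell_e+\lambda_c\lambda_d\mu\,d\theta_e .
\]
By the implicit function theorem, the equations of $P^S$ near a point of $W^S$ are equivalent, both exactly and to first order, to equations
\begin{equation}\label{eq:spring}
\Delta\ell_e=h_e(\Delta\theta_e)\quad(e\in S),\qquad \Delta\ell_e=0\quad(e\notin S).
\end{equation}
Here $h_e$ is analytic, $h_e(0)=0$, and $h_e$ does not depend on the point of $W$. The number $k_e:=h_e'(0)$ tends to $0$ with $\lambda_c\lambda_d$, and we control its sign. We arrange that $0<k_e<1/C$. Let $\kappa$ be the diagonal matrix with entries $k_e$ on $S$ and $0$ elsewhere. We claim that, at any point of $W$,
\begin{equation}\label{eq:key}
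v\perp\ker d\ell,\quad d\ell(v)=\kappa\xi,\quad\langle\kappa\xi,\xi-d\theta(v)\rangle=0
\qquad\Longrightarrow\qquad \xi_S=0 .
\end{equation}
Indeed, the hypotheses and \eqref{eq:C} give $\sum k_e\xi_e^2\le C\sum k_e^2\xi_e^2$.

{\bf (b):} Let $w$ solve the linearization of \eqref{eq:spring}, so that $d\ell(w)=\kappa\xi$ with $\xi=d\theta(w)$. Write $w=u+v$ with $u\in\ker d\ell$ and $v\perp\ker d\ell$. Then $\xi-d\theta(v)=d\theta(u)$, so \eqref{eq:orth} and \eqref{eq:key} give $\xi_S=0$. Hence $d\ell(w)=0$ as well.

{\bf (c):} A solution of \eqref{eq:spring} with $\Delta\theta_S=0$ has $\Delta\ell=0$. So if (c) fails, the curve selection lemma gives an analytic path $\q(t)$ of solutions, starting in $W$, with
\[
\Delta\theta_S(\q(t))=\xi t^r+O(t^{r+1}),\qquad \xi\ne0,\quad r\ge1 .
\]
Extend $\xi$ by zero outside $S$. Then $\Delta\ell(\q(t))=\kappa\xi t^r+O(t^{r+1})$. By regularity we can write $\q(t)=m(t)+v(t)$ analytically, with $\Delta\ell(m(t))=0$ and $v(t)\perp\ker d\ell_{\q(0)}$. Since
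\[
\Delta\ell(\q(t))=d\ell_{m(t)}(v(t))+O(|v(t)|^2),
\]
we get $v(t)=v_0t^r+O(t^{r+1})$ with $d\ell(v_0)=\kappa\xi$. It follows that
\[
\Delta\theta_S(m(t))=(\xi-d\theta(v_0))_S\,t^r+O(t^{r+1}).
\]
Now apply \eqref{eq:orth} at $m(t)$, with $u=m'(t)$ and $w=v(t)$. This gives
\[
\Big\langle\Delta\ell(\q(t)),\frac{d}{dt}\theta(m(t))\Big\rangle=O(t^{2r}).
\]
The coefficient of $t^{2r-1}$ on the left is $r\langle\kappa\xi,\xi-d\theta(v_0)\rangle$. So $\xi=0$ by \eqref{eq:key}, a contradiction.

{\bf (d):} A simplexwise linear map is an embedding exactly when disjoint simplices have disjoint images. For an input of bit size $b$, the distances between such images are at least $2^{-\mathrm{poly}(b)}$. Each edge of $S$ excludes at most two values of $\eta$. By Cramer's rule for the rigidity matrix we may take $C=2^{\mathrm{poly}(b)}$. So $\eta$ and the $\lambda_i$ can be chosen with polynomially many bits, and the sign of $\mu$ is read off from a determinant.
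\end{proof}

\section{Computing with hinges}\label{sec:hinge}

\subsection{Hinge structures}

Once angles can be frozen, a whole region of a polyhedron can be made to act as one rigid body. Only the hinges between the regions then matter.

\begin{definition}
A \defn{hinge structure} $(H,\rho)$ is a locally finite graph $H$, drawn in $\RR^2$ with PL edges and no crossings, together with a map $\rho$ from its vertices to $\RR^3$ that separates the two ends of each edge. The \defn{hinge} of an edge $uv$ is the segment $[\rho(u),\rho(v)]$. The \defn{panels} are the components of $\RR^2\setminus H$.

A \defn{position} assigns an orientation preserving isometry of $\RR^3$ to each panel, so that the isometries on the two sides of an edge agree on its hinge. The \defn{angle} of an oriented edge is the angle through which its left panel has turned about the hinge, relative to its right panel. It does not depend on the orientation. \defn{First order motions} are defined in the same way, using infinitesimal isometries.
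\end{definition}

We only consider positions near the identity. When $H$ is finite we hold the unbounded panel fixed. All the panels around a vertex $v$ agree at $\rho(v)$. Deleting an edge from $H$ is the same as requiring its angle to be zero.

A structure is \defn{periodic} if $H$ is invariant under a lattice $\Lambda=N\ZZ^2$, with $N$ a positive integer, and $\rho(v+\lambda)=\rho(v)+(\lambda,0)$ for $\lambda\in\Lambda$. Maps and isotopies are periodic if they commute with $\Lambda$. We will often enlarge the period, by passing to a multiple of $N$.

\begin{definition}
Let $g=(g_1,\dots,g_m)$ be a list of polynomials in $x\in\RR^n$, with integer coefficients and no constant terms, that begins with $x_1,\dots,x_n$. A finite hinge structure \defn{computes} $g$ if it has an analytic family of positions, parameterized by $x$ near $0$ and starting at the identity, and edges $e_1,\dots,e_m$ such that:
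\begin{enumerate}[\rm ({C}1)]
\item The angle of $e_i$ is $\psi_i(g_i(x))$, where $\psi_i$ is analytic, $\psi_i(0)=0$ and $\psi_i'(0)\ne0$.
\item A first order motion in which $e_1,\dots,e_n$ do not turn is zero.
\end{enumerate}
The same definition applies to a polyhedron, using points of $\CC(P)$, the angles $\Delta\theta_e$, and first order flexes.
\end{definition}

A polyhedron that computes $g$ has $\dim K\le n$ by (C2), and its family is immersed by (C1). So it is regular, and $x$ is a chart on $\CC(P)$ near $\p$.

The goal of this section is the following proposition. We need one periodic structure for all $g$ because the construction of Section~\ref{sec:embed} comes with no bound on its size. It will be carried out only once.

\begin{proposition}\label{prop:machine}
There is a periodic hinge structure $(H,\rho)$, with $\rho$ injective and rational, such that every list $g$ is computed by a finite subgraph of $H$. The subgraph lies in a square of polynomial size and can be found in polynomial time.
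\end{proposition}

\subsection{Tiles}

Our variables will be real numbers $s$ close to $1$. For $a\ne0$ put
\[
\varphi_a(s):=2\arctan(as)-2\arctan a .
\]
Then $\varphi_a(1)=0$, $\varphi_a'(1)\ne0$ and $\varphi_{-a}=-\varphi_a$.

A \defn{tile} is the graph of an octahedron, drawn inside one of its faces. It has three corners, three sides, and three inner vertices $Q_1,Q_2,Q_3$. The \defn{flap} on side $i$ is the triangle spanned by that side and $Q_i$. The next lemma constructs Bricard's octahedra of the third type.

\begin{lemma}\label{lem:tile}
Fix the corners of a tile at three non-collinear points, and let $u_1,u_2,u_3$ be the side vectors, taken counterclockwise. Let $a_1,a_2,a_3$ be non-zero numbers with generic ratios. Then the $Q_i$ can be placed at distinct points so that the tile has a family of positions in which flap $i$ turns about $u_i$ through the angle $\varphi_{a_i}(s)$. Every first order motion fixing the corners is tangent to this family.

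Each $Q_i$ is a rational function of $(a_1,a_2,a_3)$ that depends on all three variables. It is a rational point if the corners and the numbers $a_i/|u_i|$ are rational.
\end{lemma}

\begin{proof}
Let $\hat u_i=u_i/|u_i|$, let $\nu=u_1\times u_2$, and let $\hat\nu=\nu/|\nu|$. The vector
\[
w_i(c,\vartheta):=c\,\hat u_i+\cos\vartheta\;\hat\nu\times\hat u_i+\sin\vartheta\;\hat\nu
\]
has squared length $1+c^2$, and it turns about $u_i$ as $\vartheta$ varies. Let $j=i+1$ (mod $3$), and let $\gamma\in(0,\pi)$ be the angle from $u_i$ to $u_j$. With $t_i=\tan(\vartheta_i/2)$, direct expansion shows that $w_i(c,\vartheta_i)\cdot w_j(c,\vartheta_j)-(1+c^2)\cos\gamma$ equals $2/((1+t_i^2)(1+t_j^2))$ times
\begin{equation}\label{eq:quad}
c\sin\gamma\,(t_j^2-t_i^2)-\cos\gamma\,(t_i^2+t_j^2)+2t_it_j .
\end{equation}
Assign to the corner between sides $i$ and $j$ the number $c$ for which \eqref{eq:quad} vanishes at $(t_i,t_j)=(a_i,a_j)$. This is a function of $a_i/a_j$ with poles at $\pm1$, so the three corners generically get different numbers.

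Put $t_i=a_is$. Through each end of side $i$ draw the line with direction $w_i(c,\vartheta_i)$, using the number $c$ of that end. These two lines meet at a point $Q_i(s)$ that is not on the line of side $i$. As $s$ varies, this point turns about that side through $\varphi_{a_i}(s)$. The form \eqref{eq:quad} is homogeneous, so it vanishes for all $s$. Thus the two lines at a corner make the constant angle $\gamma$, and the triangle formed by that corner, $Q_i$ and $Q_j$ is non-degenerate and moves rigidly.

The triangle $Q_1Q_2Q_3$ is also non-degenerate. Otherwise $Q_3$ would be a fixed affine combination of $Q_1$ and $Q_2$, and so would keep its distance from the corner opposite side $3$. This is impossible, as $Q_3$ turns about side $3$.

A first order motion is therefore determined by $dt_1,dt_2,dt_3$. The form \eqref{eq:quad} has discriminant $4(1+c^2)\sin^2\gamma>0$, so its linearization says that $dt_i/a_i=dt_j/a_j$. Hence the motion is tangent to the family.

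The point $Q_i=Q_i(1)$ depends on $a_i$ through the plane of its flap, and on the other two parameters through the numbers $c$. Finally, suppose that the data are rational. Multiplying \eqref{eq:quad} by $|u_i||u_j|$ shows that $c|\nu|$ is rational. So $w_i(c,0)$ is parallel to the rational vector $c|\nu|u_i+\nu\times u_i$. The rotation about $u_i$ with $t_i=a_i$ is rational too, being given by the quaternion $1+a_i\hat u_i$.
\end{proof}

\subsection{Circuits}

A \defn{gate} of type $(a,b,c)$, where $a,b,c$ are non-zero rationals, is an equation
\begin{equation}\label{eq:gate}
\varphi_a(s_1)+\varphi_b(s_2)=2\varphi_c(s_3).
\end{equation}
Its variables need not be distinct. A \defn{circuit} is a finite system of gates and equations $s=1$, with some of the variables marked as inputs. We require the Jacobian with respect to the other variables to be square and invertible at $(1,\dots,1)$. Every variable is then an analytic function of the inputs, and we call such functions \defn{available}.

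\begin{lemma}\label{lem:circuit}
There is a finite set of gate types such that, for every list $g$, some circuit using these types has inputs $1+x_1,\dots,1+x_n$, has all the $1+g_i(x)$ among its variables, and has a planar incidence graph of gates and variables. It can be found in polynomial time.
\end{lemma}

\begin{proof}
Compositions of available functions are available. The gate $\varphi_1(s)+\varphi_1(s)=2\varphi_1(s')$ says that $s=s'$. So the solution of a square non-singular system of equations between available functions is available. Two gates with a common right hand side give
\[
\varphi_a(s_1)+\varphi_b(s_2)=2\varphi_1(r)=\varphi_c(s_3)+\varphi_1(1),
\]
and so we can add angles.

Call a function $z$ with non-zero rational initial value $z_0$ available if $z/z_0$ is. Non-zero rational multiples of $z$ are then available. Let
\[
R_u(z):=\frac{z+u}{1-uz},
\]
which adds $\arctan u$ to $\arctan z$, modulo $\pi$. By adding angles, $R_u(z)$ is available when $u$ is a rational constant with $R_u(z_0)\ne0,\infty$. It is also available when $u=\tan(\varphi_1(r)/2)$ for a variable $r$.

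Now consider
\[
h(z):=R_{-1/2}(2R_1(z))=\frac{5z+3}{4}.
\]
We can apply $h$ and $h^{-1}$ whenever $z_0$ avoids a finite set. We have $h(c(1+x))=h(c)(1+\lambda x)$ with $\lambda=5c/(5c+3)$. So $1+x\mapsto1+\lambda x$ is available for all but finitely many rationals $\lambda$. Composing two such maps gives every non-zero rational $\lambda$.

To multiply, we use the M\"obius transformation
\[
T_u:=R_{u_1}\circ(D\circ R_{u_2}\circ D^{-1})\circ(h\circ R_{u_3}\circ h^{-1}),\qquad D(z):=2z .
\]
At $u=0$ it is the identity. Its three partial derivatives there are non-zero multiples of $1+z^2$, $4+z^2$ and $25+(4z-3)^2$, which form a basis of the polynomials of degree at most two. Choose distinct rationals $c_1,c_2,c_3$ outside the finite exceptional set. The equations $T_u(c_i)=c_is$ are then non-singular in $u$. They force $T_u(z)=sz$, since a M\"obius transformation is determined by three values. So $ss'=T_u(c_1s')/c_1$ is available, and implicitly so is $s'/s$. Hence
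\[
\frac{s+s'}2=s\Big(1+\frac12\Big(\frac{s'}s-1\Big)\Big)
\]
is available. In terms of $x=s-1$ and $x'=s'-1$, we now have three fixed circuits, for $-x$, for $x+x'$, and for $xx'=(ss'-1)-x-x'$. Polynomially many copies of these evaluate $g$, using repeated doubling and squaring.

Finally, draw the incidence graph with polynomially many crossings. We remove each crossing by the usual three-gate device (compare \cite{mccoll}). Where edges carrying $s$ and $s'$ cross, add variables $r,\tilde s,\tilde s'$ and gates of type $(1,1,1)$ on the triples $(\tilde s',s,r)$, $(s,s',r)$ and $(s',\tilde s,r)$. These force $\tilde s=s$ and $\tilde s'=s'$, and they can be drawn around $r$ without crossings.
\end{proof}

We include the type $(b,a,c)$ along with each type $(a,b,c)$, so that the three edges at a gate may come in either cyclic order.

\subsection{A periodic machine}

\begin{proof}[Proof of Proposition~\ref{prop:machine}]
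{\bf The structure.} Take a periodic honeycomb graph. Label a periodic set of widely spaced nodes by gate types, using all the types above, and call the other nodes junctions. Thicken the honeycomb as follows.
\begin{itemize}
\item A face becomes a \defn{ground panel}.
\item An edge becomes a \defn{strip} of ten triangles $v_iv_{i+1}v_{i+2}$, $0\le i\le9$. The edges $v_iv_{i+1}$ are its \defn{rungs}. The even vertices lie on one neighboring panel and the odd vertices on the other.
\item A junction becomes a triangle, whose sides are the end rungs of three strips.
\item A gate node becomes a counterclockwise quadrilateral $X_0X_1X_2X_3$. Its \defn{ports} $X_0X_1$, $X_1X_2$ and $X_2X_3$ are the end rungs of three strips. The side $X_3X_0$ borders a ground panel. Inside the quadrilateral, one more strip runs from $X_0X_1$ to $X_2X_3$. It separates two \defn{island panels}.
\end{itemize}
Choose $\rho$ periodic and rational, with $\rho(X_i)=\rho(X_0)+(i,0,0)$ at each gate node, and otherwise generic.

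Put a tile in every triangle. At a node of type $(a,b,c)$, the tiles outside $X_0X_1$, $X_2X_3$ and $X_1X_2$ have the parameters $a$, $b$ and $c$ on these sides. The tiles inside $X_0X_1$ and $X_2X_3$ have the parameters $1$ and $-1$ there. On every other rung, the two tiles have opposite parameters. Subject to this, each parameter is a generic rational multiple of the length of its side. This defines $(H,\rho)$.

A tile has at most one prescribed parameter, and it shares at most one parameter with any other tile. So by Lemma~\ref{lem:tile} we can move each of its inner vertices while leaving any given other tile alone. Enlarge the period until each tile is far from its own translates. A small perturbation of the parameters then makes $\rho$ injective.

{\bf Its motions.} The seven rungs joining $v_2,\dots,v_9$ have Pl\"ucker vectors that span $\bigwedge^2\RR^4$. Indeed, this is a Zariski open condition, and it holds for the walk $1,2,3,1,4,2,3,4$ on the vertices of a tetrahedron. A first order motion preserves the lengths of the rungs, so it moves the two panels beside a strip together. We may therefore take all the ground panels to be fixed. The two island panels of a gate node can only turn together, about the line through the $\rho(X_i)$.

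By Lemma~\ref{lem:tile}, every first order motion is thus tangent to the following family of positions. Turn each island, with its strip, through an angle $t$ of its own. Then give each tile $T$ a value $s_T$ of its own. In this family a side of $T$ that borders a ground panel has angle $\varphi_a(s_T)$, where $a$ is the parameter of that side. A rung between $T$ and $T'$ that is not a port has angle $\varphi_a(s_T)-\varphi_a(s_{T'})$. Deleting this rung imposes $s_T=s_{T'}$.

Suppose that at a gate node we delete the inner rungs, so that the inner tiles have a common value $s_0$. Deleting the three ports then imposes
\[
\varphi_a(s_1)+t+\varphi_1(s_0)=0,\qquad
\varphi_b(s_2)+t-\varphi_1(s_0)=0,\qquad
\varphi_c(s_3)+t=0,
\]
where $s_1,s_2,s_3$ belong to the outer tiles. These equations determine $t$ and $s_0$, and what remains is \eqref{eq:gate}. The same holds for their linearizations.

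{\bf The subgraph.} Draw the circuit of Lemma~\ref{lem:circuit} on a grid of polynomial size and magnify the drawing. In this way we assign to each gate a node of its type, and to each variable a tree of strips and junctions containing at least one strip. The trees are disjoint, and they lead to the appropriate ports.

Call a tile active if it lies in one of these trees or inside a gate node that is in use. Keep the edges of the active tiles and the sides $X_3X_0$ of the nodes in use. From these, delete the ports and all rungs between two active tiles. For each equation $s=1$, also delete one side along which the tree of $s$ borders a ground panel.

By the discussion above, solutions of the circuit give positions of this subgraph, and its first order motions correspond to the solutions of the linearized circuit. Let $e_i$ be a remaining side along which the tree of $1+g_i$ borders a ground panel. Its angle is $\varphi_a(1+g_i(x))$ for some $a$. So (C1) and (C2) hold.
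\end{proof}

\begin{remark}\label{rem:rational}
Since $\tan(\varphi_a(s)/2)$ is a M\"obius function of $s$, each $x_i$ is a rational function of the isometries of two panels.
\end{remark}

\section{Removing self-intersections}\label{sec:embed}

A panel may be realized by a surface of any shape that has the right boundary. So we can pass an embedded surface through the hinges, provided that they form an unknotted graph in space. We now show how to unknot this graph without changing its motions.

\subsection{Crinkles}

\begin{definition}
Let $A\ne B$ be points of a hinge, let $\tau$ be a half-turn of $\RR^3$, and let $N$ be a point. Put $A'=\tau A$, $B'=\tau B$ and $N'=\tau N$. To \defn{insert a crinkle} is to replace the part $AB$ of the edge by the path $\alpha=AB'A'B$, and to join $N$ and $N'$ to all four vertices of $\alpha$. In the plane, $N$ is drawn to the left of $\alpha$ and $N'$ to the right. The crinkle is \defn{generic} if no four of its six points are coplanar.
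\end{definition}

A crinkle is a line-symmetric Bricard octahedron with the edge $AB$ removed. For given $A$ and $B$, it is generic for almost all $\tau$ and $N$. The next lemma is classical \cite{bricard,con77}. We include a proof because we need its first order part.

\begin{lemma}\label{lem:crinkle}
Insert a generic crinkle on an edge $e$. Then the positions and the first order motions of the old structure extend uniquely to the new one, and there are no others. The extension is analytic. The angle of $AN$ is an analytic function of the old angle of $e$, with non-zero derivative.
\end{lemma}

\begin{proof}
The panels on the two sides of the crinkle agree at $A$ and $B$, so they are still hinged along the same line. Their isometries determine the points $A,B,N,N'$. The point $B'$ is then determined by its three independent bars to $A,N,N'$, and $A'$ by its bars to $B,N,N'$.

We must check that $|A'B'|$ is constant. We have $|NB|=|N'B'|$ and $|N'B|=|NB'|$ throughout. So the tetrahedron $NN'BB'$ has a symmetry $\tilde\tau$, close to $\tau$, that exchanges $N$ with $N'$ and $B$ with $B'$. The point $\tilde\tau A$ is close to $A'$ and has the same distances to $B,N,N'$. Hence $\tilde\tau A=A'$, and $|A'B'|=|AB|$.

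Suppose that $AN$ does not turn in some first order motion. Then $A,B,N,B'$ move as a rigid body. So does $N'$, which has independent bars to $A,B,B'$. Hence $e$ does not turn.
\end{proof}

In particular, a structure that computes $g$ still does so after generic crinkles are inserted.

\subsection{Unknotting the hinges}

A periodic PL embedding of $H$ in $\RR^3$ is \defn{standard} if it is the restriction to $H\times\{0\}$ of a periodic PL homeomorphism of $\RR^3$. This property is preserved by periodic ambient isotopy, and so by small periodic perturbations of the vertices. We freely use PL general position and isotopy extension \cite{rs}, in the quotient $(\RR^2/\Lambda)\times\RR$.

\begin{proposition}\label{prop:unknot}
Let $(H,\rho)$ be a periodic hinge structure with $\rho$ injective. After enlarging the period, one can insert finitely many orbits of generic crinkles, one after another, so that the hinges of the resulting structure $(H',\rho')$ form a standard embedding of $H'$. If $\rho$ is rational, then $\rho'$ can be taken to be rational.
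\end{proposition}

We first note that a crinkle lying on an embedded disc behaves like its path $\alpha$. No symmetry is assumed in the next lemma.

\begin{lemma}\label{lem:disc}
Let $\Gamma$ be a standard embedding, and let $\alpha=AB'A'B$ be a polygonal arc inside one of its edges. Suppose that the cones over $\alpha$ from two points $N,N'$ form an embedded disc $D$ that is disjoint from its translates, with $D\cap\Gamma=\alpha$. Then joining $N$ and $N'$ to the vertices of $\alpha$, periodically, gives a standard embedding of the graph with the crinkles inserted.
\end{lemma}

\begin{proof}
Apply a periodic PL homeomorphism that takes $\Gamma$ to $H\times\{0\}$. By an ambient isotopy preserving the graph, shrink $D$ to a narrow band along $\alpha$, and then shorten the band along the edge. We may end with a band that consists of two flat pieces meeting along a straight segment. Turn these pieces about the segment into the horizontal plane, with the piece containing $N$ on the left.
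\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unknot}]
We call the third coordinate the height, and its level sets the levels.

{\bf Step 1: Separating the hinges.} On every edge insert a generic crinkle in which $A$ and $B$ are the ends of the hinge. Enlarge the period until each crinkle is far from its own translates, and then perturb the orbits independently.

Any two points, and any two lines, are exchanged by some half-turn. So as $\tau$ and $N$ vary, a hinge with two new ends can lie on any line, and a hinge with one old end can lie on any line through that end. The old vertices are distinct. For generic choices the hinges therefore form an embedded graph $\Gamma$, and no hinge is horizontal. We keep the name $H$ for the new plane graph.

{\bf Step 2: Comparison with a standard graph.} Choose a parallel projection onto the horizontal plane that is injective on the vertices of $\Gamma$. A periodic PL homeomorphism of the plane takes the vertices of $H$ to their projected positions. Lift the image of $H$ along the direction of projection, so that the vertices return to their places and the height is strictly monotone on each edge. The result $\Gamma^*$ lies on the graph of a periodic PL function, so it is standard.

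Corresponding edges of $\Gamma$ and $\Gamma^*$ are graphs of PL maps from the same interval of heights to $\RR^2$, with the same end values. Join these maps by a generic periodic homotopy that fixes the ends. At finitely many moments, one edge passes through another, together with all their translates. These passages occur at distinct heights, none of which is the height of a vertex. Between these moments, the homotopy extends to an ambient isotopy that preserves the levels.

Up to such isotopy, a passage inserts a full twist of two strands along a short arc in a level. Pull these arcs back by the preceding isotopies. We find that $\Gamma$ becomes standard when full twists are inserted along finitely many arcs, each embedded in its own level torus $(\RR^2/\Lambda)\times\{z\}$.

{\bf Step 3: Straightening the arcs.} The lifts of one such arc to $\RR^3$ are disjoint, so the twists along them can be moved up or down independently. Enclose each lift in a round horizontal disc. Enlarge the period until each disc, magnified tenfold about its center, is disjoint from its translates. Then give the different orbits of twists different heights.

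Each twist is now a pure braid on the points $x_1,\dots,x_r$ where $\Gamma$ meets its disc. For $i<j$, join $x_j$ to $x_i$ by an arc of two segments, bent at a generic point near the midpoint. Choose these so that, for fixed $j$, the arcs meet only at $x_j$. The full twists along these arcs generate the pure braid group. This is Artin's combing \cite[Chapter 1]{birman}: the twists with $j=r$ generate the free group of braids in which only $x_r$ moves, and one proceeds by induction.

We write each braid in these generators and give each factor its own level. It remains to realize a full twist, of either sign, along an arc $x\,y\,x'$ in a level. Here $x$ and $x'$ lie on hinges $e$ and $e'$, and $y$ is a generic point near their midpoint.

{\bf Step 4: Realizing a twist.} Measure heights from this level, and let $\eps>0$ be small. Let $A$ and $B$ be the points of $e$ at heights $-4\eps$ and $4\eps$. Let $M$ be their midpoint, and put $d=y-x$. Insert the long flat crinkle
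\[
N=M+2d,\qquad N'=M+3d,\qquad B'=A+5d,\qquad A'=B+5d .
\]
Its half-turn has as axis the normal to its plane at $M+\frac52d$. Do the same on $e'$, using the heights $-\eps$ and $7\eps$ and the vector $d'=y-x'$.

The segments $\sigma=[x,x+5d]$ and $\sigma'=[x',x'+5d']$ lie in the magnified disc. They cross at $y$, and they meet $\Gamma$ only at $x$ and $x'$, respectively. Consider first just the two paths $\alpha$. Tilt their horizontal parts slightly and read the height as time. The first point goes out along $\sigma$, the second goes out along $\sigma'$, the first returns, and then the second returns. This loop is the boundary of the square $\sigma\times\sigma'$. The square contains exactly one collision, at $(y,y)$, and is transverse to the set of collisions there. So the braid is a full twist along $x\,y\,x'$. Exchanging the roles of $e$ and $e'$ gives its inverse.

Next consider the six triangles of a crinkle. They lie in the parallelogram $ABA'B'$, outside the triangle $ANB$. The two parallelograms meet only within $O(\eps)$ of $y$. There, up to $O(\eps^2)$, the triangles of the two crinkles occupy the heights
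\[
[-4\eps,-2\eps]\cup[2\eps,4\eps]\qquad\text{and}\qquad[-\eps,\eps]\cup[5\eps,7\eps].
\]
So the two sets of triangles are disjoint. Each meets the remaining part of $\Gamma$ only at its own points $A$ and $B$.

Suppose for a moment that, in each of these crinkles, we push $N$ and $N'$ slightly to opposite sides of its plane. Its six triangles then form an embedded disc. By Steps 2 and 3 and Lemma~\ref{lem:disc}, the resulting graph is standard. We cannot really make this push, since it destroys the symmetry. Without it, each flat crinkle has exactly two double points, where $AN'$ crosses $NB'$ and where $BN'$ crosses $NA'$. The push shows that the graph becomes standard if each double point is resolved in a suitable way.

{\bf Step 5: Resolving a double point.} Here we use a small crinkle, as Connelly did \cite{con77}. Take Cartesian coordinates $(\xi,\eta,\zeta)$ with a very small unit, such that the first hinge lies on the $\xi$-axis, the second lies in the plane $\zeta=0$, and they cross at $(1,0,0)$. Direct the $\zeta$-axis so that the first hinge is required to pass on the side $\zeta<0$. Insert on the first hinge the crinkle with $\tau(\xi,\eta,\zeta)=(\zeta,-\eta,\xi)$ and
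\[
A=(-2,0,0),\quad B'=(0,0,2),\quad A'=(0,0,-2),\quad B=(2,0,0),\quad N,N'=(-1,\pm\delta,-1).
\]
The path $\alpha$ is a simple arc in the plane $\eta=0$. It is isotopic, in that plane minus $(1,0,0)$, to the required detour. The cones over $\alpha$ form an embedded disc in the slab $|\eta|\le\delta$, which meets the rest of the first hinge only at $A$ and $B$. Apart from $B$, every point of the disc with $\zeta\ge0$ has $\xi\le0$. For small $\delta$, the part of the second hinge in the slab has $0<\xi<2$, so it misses the disc. By Lemma~\ref{lem:disc}, once this is done at every double point, the hinges form a standard embedding.

{\bf Step 6: Perturbation.} The crinkles of Steps 4 and 5 are not generic. Perturb the data $A,B,\tau,N$ of all the crinkles in their order of insertion, keeping $A$ and $B$ on their hinge (and at its ends in Step 1). We can make every crinkle generic, and rational if $\rho$ is. For a small enough perturbation the embedding remains standard.
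\end{proof}

\section{Proofs of the main results}

\subsection{From hinges to polyhedra}

Let $(H',\rho')$ be given by Proposition~\ref{prop:unknot}, and let $\Phi$ be a periodic PL homeomorphism that takes $H'\times\{0\}$ to the hinges. Triangulate the slab $\RR^2\times[-1,0]$ periodically, so that $\Phi$ is linear on simplices, and so that $H'\times\{0\}$ and the walls of the period cells are subcomplexes. If $\rho'$ is rational, perturb the images of the vertices to rational points, keeping those on hinges on their hinges. The slab stays embedded.

A finite subgraph $H_0\subset H$, with its crinkles inserted, becomes a finite subgraph $H_0'\subset H'$. Choose a square $Q$, made of period cells, that contains $H_0'$ in its interior. Then
\begin{equation}\label{eq:box}
P_0:=\Phi\big(\partial(Q\times[-1,0])\big)
\end{equation}
is an embedded polyhedron. Let $S$ be the set of its edges that do not lie in $H_0'$. The regions into which $H_0'$ cuts the sphere correspond to the panels of $H_0'$. Keeping the angles on $S$ fixed means exactly that each region moves rigidly. So near $P_0$, the points of $\CC_S$ are the positions of $H_0'$, and the first order flexes with $d\theta_S=0$ are its first order motions. The hinge angles are the changes in the dihedral angles, up to sign.

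\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Draw the graph of $P$ in the plane, and regard it as a hinge structure $H_0$. Repeat it with a large period to get a periodic structure with $\rho$ injective. Take $P'=P_0$. By Lemma~\ref{lem:crinkle}, the flexes of $P$ extend to $P'$ for small times.
\end{proof}

\begin{proposition}\label{prop:computer}
Every list $g$ is computed by an embedded polyhedron with rational coordinates, which can be found in polynomial time. On its family of realizations, the $x_i$ are rational functions of the vertex coordinates.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:unknot} once and for all to the structure of Proposition~\ref{prop:machine}. Given $g$, let $H_0$ be the subgraph that computes it. By Lemma~\ref{lem:crinkle}, $H_0'$ computes $g$ too. The polyhedron \eqref{eq:box} consists of polynomially many translates of finitely many fixed rational triangles. Apply Proposition~\ref{prop:freeze} to $P_0$ and $S$, with $W$ a single point. For $P_0^S$, part (a) gives (C1), part (b) gives (C2), and part (d) gives the running time. The last statement follows from Remark~\ref{rem:rational}, since the isometry of a region is a polynomial function of the vertices of one of its triangles.
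\end{proof}

\subsection{Universality and hardness}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
By taking a sum of squares, write $Z$ as the zero set of one real polynomial $f(z)=\sum_{|\alpha|\le D}c_\alpha z^\alpha$. We treat the scale and the coefficients as further variables. Put
\[
\hat f(x,r,b):=\sum_{|\alpha|\le D}b_\alpha x^\alpha r^{D-|\alpha|},
\qquad\text{so that}\qquad \hat f(\eps z,\eps,\eps c)=\eps^{D+1}f(z).
\]
Let $P_1$ be an embedded polyhedron that computes the list $(x,r,b,\hat f)$. Let $\Theta:U\to\CC(P_1)$ be its chart. Take $U$ so small that the points of $\Theta(U)$ are regular and embedded, and that on $U$ each angle in (C1) determines the value of its polynomial.

Since $Z$ is compact, for small $\eps>0$ we can define
\[
W:=\{\Theta(\eps z,\eps,\eps c):z\in Z\}.
\]
Move the base configuration to a point of $W$, and let $S$ consist of the edges that carry $r$, the $b_\alpha$ and $\hat f$. Then $W=\CC_S\cap\Theta(U)$, so $W$ is compact and is open in $\CC_S$.

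Let $P=P_1^S$ be given by Proposition~\ref{prop:freeze}, and put $\Psi(z):=\Theta(\eps z,\eps,\eps c)^S$. This is an analytic embedding near $Z$, because $\q^S$ retains the vertices of $\q$. The set $\Psi(Z)=W^S$ is compact, and it consists of embedded polyhedra by part (a). It is open in $\CC(P)$ by part (c). So it is a union of components. The inverse $z=x/\eps$ is rational by Proposition~\ref{prop:computer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We use two results of Schaefer \cite{schaefer}. First, rigidity of frameworks with rational coordinates is in $\forall\RR$. Second, it is $\forall\RR$-hard to decide whether the origin is the only common real zero of given homogeneous polynomials $f_1,\dots,f_m$ of positive degree with integer coefficients.

Given such polynomials, use Proposition~\ref{prop:computer} to find an embedded polyhedron $P$ that computes $(x,f_1,\dots,f_m)$. It is regular. Let $S$ consist of the edges that carry the $f_i$, and form $P^S$ with $W=\{\p\}$. All of this takes polynomial time. By Proposition~\ref{prop:freeze}(c), $P^S$ is rigid if and only if the origin is an isolated zero of the $f_i$. By homogeneity, this happens if and only if it is the only zero.
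\end{proof}

\subsection{Potentials and rigidity orders}

\begin{proof}[Proof of Theorem~\ref{thm:pot}(b)]
Let $P=(G,\p)$ be an embedded polyhedron that computes all the monomials of degrees $1,\dots,k$ in $n$ variables. In the proof of part (a) we may take $J=\{e_1,\dots,e_n\}$. Near $\p$, the set $\CC(P)$ is an $n$-manifold contained in $\{y=0\}$, so the two agree. Hence $F(x,0)=0$.

The coordinates $x=\Delta\theta_J$ differ from the inputs by an invertible change of each variable separately. So by (C1) and \eqref{eq:F}, the edge $e$ that carries the monomial with exponent $\alpha$, where $|\alpha|\ge2$, satisfies
\[
\frac{\partial F}{\partial y_e}(x,0)=c_\alpha x^\alpha+O(|x|^{|\alpha|+1}),\qquad c_\alpha\ne0 .
\]
Let $T(y)$ be the part of degrees $2,\dots,k$ in the Taylor series of $F(\cdot,y)$ at $x=0$. We have shown that $T(0)=0$ and that $T$ is a submersion at $0$. So for small $\eps>0$ there is a small $y^*$ with $T(y^*)=\eps f$.

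The configuration with coordinates $(0,y^*)$ is embedded. The Hessian of $F(\cdot,y^*)$ vanishes at the origin, so this configuration has $\dim K=n$, and the same set $J$ can be used for it. Its potential is $F(\cdot,y^*)$ minus its constant and linear terms, which is $\eps f+O(|x|^{k+1})$.
\end{proof}

It remains to find gradients with prescribed exponents. We begin with maps that need not be gradients.

\begin{lemma}\label{lem:map}
For every rational $\mu\ge3$ there is a polynomial map $g$ with an isolated zero at the origin and $L(g)=\mu$.
\end{lemma}

\begin{proof}
Write $\mu=2+p/q$ with integers $p\ge q\ge1$. In the variables $z_0,\dots,z_p$, let $g$ have the components
\[
z_iz_j-z_kz_l\quad(i+j=k+l),\qquad z_p^2,\qquad z_0z_p,\qquad z_0z_q-z_0^3 .
\]
The trajectory $z_i=t^{q+i}$ has order $q$, and $g$ has order $2q+p=\mu q$ along it.

Suppose that $g=o(|z|^\mu)$ along some trajectory. The quadratic parts of the components have no common zero off the $z_0$-axis, so $v_i:=z_i/z_0\to0$ for $i\ge1$. Dividing by $z_0^2$, we see that $v_{i+1}-v_1v_i$, $v_p$ and $v_q-z_0$ are all $o(|z_0|^{p/q})$. Hence $v_i=v_1^i+o(|z_0|^{p/q})$ for all $i$. Taking $i=p$ gives $v_1=o(|z_0|^{1/q})$. Taking $i=q$ then gives $z_0=o(|z_0|)$, a contradiction. So the zero is isolated, by curve selection, and \eqref{eq:L} gives $L(g)=\mu$.
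\end{proof}

\begin{lemma}\label{lem:grad}
For every rational $\nu\ge3$ there is a polynomial $f=O(|x|^3)$ with an isolated critical point at the origin and $L(\nabla f)=\nu$.
\end{lemma}

\begin{proof}
Put $\mu=\frac34(\nu+1)$, so that $3\le\mu\le\nu$. Take $g$ from Lemma~\ref{lem:map}, and let
\[
f(z,w):=w\cdot g(z)-\tfrac14|w|^4 .
\]
Then $\nabla_wf=g(z)-|w|^2w$, and along any trajectory
\begin{equation}\label{eq:dot}
\nabla_zf\cdot z'=w\cdot\frac{d}{dt}g(z).
\end{equation}

Suppose that a trajectory $(z(t),w(t))$ has order $j$ and that $\ord\nabla f>\nu j$. Let $r:=\min(\ord g(z),3\ord w)$. Either $z$ or $w$ has order $j$, so $r\le\mu j\le\nu j$. Hence $g(z)$ and $|w|^2w$ have the same leading term, of order $r$. The right side of \eqref{eq:dot} then has order exactly $\frac43r-1$, which is at most $(\nu+1)j-1$. The left side has larger order, a contradiction. So the critical point is isolated and $L(\nabla f)\le\nu$.

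For the other inequality, curve selection gives a trajectory $z(t)$ that minimizes $|g|$ on each small sphere about the origin. If its order is $j$, then $\ord g(z)=\mu j$. Put $w=|g(z)|^{-2/3}g(z)$. After replacing $t$ by $t^3$ we may assume that $w(t)$ is analytic. Its order is $\mu j/3\ge j$, and $\nabla_wf=0$. By Lagrange multipliers, $\nabla_zf$ is parallel to $z$. The leading coefficients of $z$ and $z'$ are parallel, so \eqref{eq:dot} gives
\[
\ord\nabla_zf=(\tfrac43\mu j-1)-(j-1)=\nu j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}]
Theorem~\ref{thm:ght} rules out all other values. A tetrahedron has order $1$. For $\nu=2$ take $f(x)=x^3$, and for rational $\nu\ge3$ take $f$ from Lemma~\ref{lem:grad}. Apply Theorem~\ref{thm:pot}(b) with $k>\max(\nu,\deg f)$. The gradient of the resulting potential is $\eps\nabla f+O(|x|^k)$. Since $|\nabla f|\ge c|x|^\nu$, its norm is comparable to $|\nabla f|$. By Theorem~\ref{thm:pot}(a), the polyhedron is rigid with order $\nu$.
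\end{proof}

\section{Examples}

\begin{example}[A cusp polyhedron]
Apply Theorem~\ref{thm:univ} to the compact curve $y^2=x^3(1-x)$. The embedded polyhedron $\Psi(0,0)$ is flexible. Every analytic path in the curve that starts at the origin has zero initial velocity, so the same is true of every finite flex. Thus the phenomenon of \cite{conser} occurs for embedded polyhedra.
\end{example}

\begin{example}[Manifolds and singularities]
By the Nash--Tognoli theorem, every closed smooth manifold is diffeomorphic to a non-singular real algebraic set \cite[Chapter 14]{bcr}. So every closed connected manifold is a component of a realization space, consisting entirely of embedded polyhedra. For the circle, we get a polyhedron that runs through its whole cycle of motion without touching itself. Every real algebraic set has an algebraic one-point compactification \cite[Chapter 3]{bcr}. So every germ of a real algebraic set is the germ of the realization space of an embedded polyhedron.
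\end{example}

\begin{example}[Flexes of high genus]
Gaifullin \cite[Section 2]{gaisurvey} asked whether the complexified curve of a one-parameter flex can have genus greater than $1$. Take $Z=\{x^{2d}+y^{2d}=1\}$. The Zariski closure of $\Psi(Z)$ is a curve. The rational map $\Psi^{-1}$ sends a component of this curve dominantly to the complex Fermat curve. By the Riemann--Hurwitz formula, that component has genus at least $(2d-1)(d-1)$. So the genus is unbounded, even for embedded polyhedra.
\end{example}

\end{document}
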